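\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{LEMMA}
\newtheorem{corollary}[theorem]{COROLLARY}
\newtheorem{prop}[theorem]{PROPOSITION}
\newtheorem{definition}[theorem]{DEFINITION}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\D}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\slim}{\operatorname*{s-lim}}
\newcommand{\proof}{\noindent{\it Proof:} }
\newcommand{\bull}{\hfill$\Box$\medskip}

\title{Asymptotic Completeness for $N$ Anyons:\\ Cone Gauges, Long-Range Forces and High-Velocity Inverse Scattering}
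\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove existence and asymptotic completeness of the channel wave operators for any number of particles in the plane with braid statistics. The statistics is an arbitrary finite-dimensional unitary representation of the braid group, or of the pure braid group, and it may be non-abelian. The pair potentials are short-range, or long-range with decay exponent $\mu>\sqrt3-1$, which includes the Coulomb force. Nothing is assumed about the bound states of the subsystems. It follows that the scattering operator is unitary and that there is no singular continuous spectrum. For short-range potentials we also compute the high-velocity limit of the scattering operator, and we reconstruct from it the representation of the pure braid group and all the pair potentials.
\end{abstract}

\section{Introduction}

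We study the scattering of $N$ quantum particles in the plane that obey braid statistics. These particles, called anyons, go back to \cite{LM,Wi}; see \cite{Lu} for a review. In the abelian case each particle carries an Aharonov--Bohm flux, and the Hamiltonian is
\begin{equation}\label{abelian}
\sum_{j=1}^N\frac1{2m_j}\Big(-i\nabla_j-\alpha\sum_{k\ne j}\frac{(x_j-x_k)^\perp}{|x_j-x_k|^2}\Big)^2+\sum_{j<k}V_{jk}(x_j-x_k).
\end{equation}
In the non-abelian case the wave function is vector valued, and it is multiplied by a unitary matrix when the particles wind around each other. The basic question of scattering theory is asymptotic completeness: does every state orthogonal to the bound states break up into bound clusters that move independently?

For $\alpha=0$ the answer is yes. It is due to Sigal and Soffer \cite{SS} for short-range potentials, with later proofs by Graf \cite{Gr} and Yafaev \cite{Ya}. For potentials that decay like $|x|^{-\mu}$, $\mu>\sqrt3-1$, it is due to Enss \cite{En} for $N=3$ and to Derezi\'nski \cite{De} for all $N$. See also \cite{DG,HS}, and \cite{Gri} for strongly singular potentials. For two anyons the relative motion is an Aharonov--Bohm problem \cite{Ru}, and the scattering theory with a potential was developed by Korff, Lang and Schrader \cite{KLS}. In relativistic quantum field theory, Bros and Mund \cite{BM} showed that braid statistics forces non-trivial two-particle scattering. To our knowledge, asymptotic completeness for $N\ge3$ interacting anyons has remained open, even for abelian statistics and compactly supported potentials. We prove it here for all $N$ and all finite-dimensional statistics, in the range of exponents of Derezi\'nski's theorem.

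The $N$-body theorems above do not apply to \eqref{abelian}. The vector potential decays only like $|x_j-x_k|^{-1}$, and for $\alpha\notin\mathbb Z$ no gauge makes it short-range. It also fails to be locally square integrable, and functions in the domain of the Hamiltonian need not have two square integrable derivatives. For non-abelian statistics there is a third difficulty: transporting one cluster around another changes their internal states, however far apart they are.

Our starting point is an idea of Ballesteros and Weder \cite{BW}, which builds on \cite{We}. They consider one particle in a long-range magnetic potential. They move the long-range part into a cone that the particle avoids, make their estimates in that gauge, and return to any other gauge by a factor that depends only on the asymptotic momentum. We do this in the configuration space of $N$ particles. In a convex cone around any direction in which the system can break up, the statistical interaction \emph{between} the clusters can be removed exactly, while the one \emph{inside} the clusters is kept (Lemma \ref{cone}). Two such gauges differ by a constant unitary map of the internal states. In \cite{BW} the direction of motion is prescribed by the incoming state. For completeness we have to treat an arbitrary state, so we first construct its asymptotic velocity, without using any gauge, and then choose the cones according to that velocity.

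The rest of the proof follows the scheme of \cite{Gr,De}. Because of the singularities, we make all commutator estimates on the form domain, with vector fields that are tangent to the collision planes. In particular, we give a version of Derezi\'nski's long-range argument that uses functions of a single first-order operator and no energy cutoffs (Section \ref{long}). The inverse problem is treated with the high-velocity method of Enss and Weder \cite{EW}, again in a cone gauge, as in \cite{BW}.

\subsection{Description of the Model and Main Results}

\paragraph{\large Description of the Model}\mbox{}\\
{\bf The Configuration Space:} We identify $\R^2$ with $\C$ and remove the center of mass:
$$
X=\Big\{x\in\C^N:\sum m_jx_j=0\Big\},\qquad |x|^2=\sum 2m_j|x_j|^2 .
$$
For a pair $\ell=(j,k)$, $j<k$, we put $L_\ell x=x_j-x_k$ and $X_\ell=\ker L_\ell$. A cluster decomposition $a$ is identified with the set of pairs that lie inside its clusters. Thus $a=\emptyset$ has $N$ clusters and $a_{\max}$ has one. We set $X_a=\bigcap_{\ell\in a}X_\ell$ and $X^a=X_a^\perp$, and we write $x=x^a+x_a=\pi^ax+\pi_ax$. Finally,
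$$
X^a_\circ=\{x\in X^a: L_\ell x\neq0\text{ for all }\ell\in a\},\qquad X_\circ=X_\circ^{a_{\max}} .
$$
The fundamental group of $X_\circ$ is the pure braid group $P_N$.

\begin{definition}[The Statistics]{\rm
A statistics is a Hermitian vector bundle $E$ of finite rank over $X_\circ$, with a flat unitary connection $\nabla$. Equivalently, it is a finite-dimensional unitary representation $\rho$ of $P_N$, the holonomy of $E$. We write $p=-i\nabla$.}
\end{definition}
The operator \eqref{abelian} corresponds to the trivial line bundle with connection $d-i\alpha\sum_\ell d\arg L_\ell x$.

\begin{definition}[The Potentials]\label{pot}{\rm
For every pair, $V_\ell=V_\ell^{\rm sr}+V_\ell^{\rm lr}$ is a sum of real functions on $\R^2$. The first is measurable, the second is smooth, and for some $\mu>0$ and $\nu<2$,
$$
|V^{\rm sr}_\ell(y)|\le C\begin{cases}|y|^{-\nu},&|y|\le1,\\ |y|^{-1-\mu},&|y|\ge1,\end{cases}
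\qquad |\partial^\beta V^{\rm lr}_\ell(y)|\le C_\beta\jb y^{-\mu-|\beta|}.
$$
We assume that either $\mu>\sqrt3-1$ or all the $V_\ell^{\rm lr}$ vanish. Decreasing $\mu$, we take $\mu<1$.}
\end{definition}

\noindent{\bf The Hamiltonians:} For any flat Hermitian bundle $E'$ over $X^a_\circ$, we denote by $H^a(E')$ the self-adjoint operator in $L^2(X^a,E')$ given by the closure of the form of
$$
p^2+\sum_{\ell\in a}V_\ell(L_\ell x)\qquad\text{on }C_0^\infty(X^a_\circ,E').
$$
This is the Friedrichs realization; we do not consider additional point interactions. The Hamiltonian of the system is $H=H^{a_{\max}}(E)$, acting in $\cH=L^2(X,E)$. For $a=\emptyset$, $E'$ is a vector space and $H^a(E')=0$.

\medskip\noindent{\bf The Channels:} Let $\kappa$ be a cluster decomposition $a\ne a_{\max}$ together with an ordering of its clusters. We define the convex cones
$$
\Omega_\kappa=\{x\in X:\operatorname{Re}x_j<\operatorname{Re}x_k\text{ if the cluster of $j$ precedes that of $k$}\},\qquad O_\kappa=\Omega_\kappa\cap X_a .
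$$
The sets $O_\kappa$ are pairwise disjoint, and those with a given $a$ cover $X_a$ up to a null set. By Lemma \ref{cone}, the restriction of $E$ to $\Omega_\kappa\cap X_\circ$ is canonically the pull-back of a flat bundle $E^\kappa$ over $X^a_\circ$. We put $H^\kappa=H^a(E^\kappa)$, and we let
$$
J_\kappa:L^2(X^a,E^\kappa)\otimes L^2(X_a)\to\cH
$$
be this identification on $\Omega_\kappa$, and zero outside. In the case \eqref{abelian}, $H^\kappa$ is the sum of the anyon Hamiltonians of the clusters, and $J_\kappa$ is multiplication by $\one_{\Omega_\kappa}\exp(i\alpha\sum_{\ell\notin a}\arg L_\ell x)$.

\medskip\noindent{\bf Wave and Scattering Operators:} Set
$$
I_a(x)=\sum_{\ell\notin a}V^{\rm lr}_\ell(L_\ell x),\qquad S_a(t,\xi)=t|\xi|^2+\int_0^tI_a(2\tau\xi)\,d\tau,\qquad
\cH_\kappa^\pm=\cH_{\rm pp}(H^\kappa)\otimes\Ran\one_{\pm O_\kappa}(p_a).
$$
Here $\cH_{\rm pp}$ is the closed span of the eigenvectors. The channel wave operators are
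\begin{equation}\label{wave}
W_\kappa^\pm=\slim_{t\to\pm\infty}e^{itH}J_\kappa\big(e^{-itH^\kappa}\otimes e^{-iS_a(t,p_a)}\big)\qquad\text{on }\cH^\pm_\kappa .
\end{equation}
We extend them by zero on the orthogonal complement. We write $W^\pm$ for their sum on $\bigoplus_\kappa\cH_\kappa^\pm$. The scattering operator is $S=(W^+)^*W^-$.

\paragraph{\large Main Results}\mbox{}\\
{\bf Asymptotic Completeness:} The next theorem and its corollary are proved in Section \ref{wavesec}.

\begin{theorem}\label{main}
Let $N\geq2$, let $E$ be any statistics, and let the potentials be as in Definition \ref{pot}. Then the limits \eqref{wave} exist, are isometric, and intertwine $H^\kappa+p_a^2$ with $H$. For each sign,
\begin{equation}\label{AC}
\cH=\cH_{\rm pp}(H)\oplus\bigoplus_\kappa\Ran W_\kappa^\pm .
\end{equation}
In particular, $S$ is unitary and $H$ has no singular continuous spectrum.
\end{theorem}

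For identical particles the masses are equal, $V_\ell^{\rm sr}$ and $V_\ell^{\rm lr}$ are even and independent of $\ell$, and $\rho$ is a representation of the full braid group $B_N$. Then the permutations act on $E$, and the physical states are the invariant sections.

\begin{corollary}[Identical Particles]\label{ident}
The physical states orthogonal to $\cH_{\rm pp}(H)$ are the orthogonal sum of one channel space for each ordered decomposition $N=n_1+\dots+n_k$, $k\ge2$. That space is the image, under the symmetrized wave operator, of the part of $\cH_\kappa^\pm$ that is invariant under permutations inside the clusters. Here $\kappa$ consists of consecutive clusters of sizes $n_1,\dots,n_k$, and their internal statistics is the restriction of $\rho$ to $B_{n_1}\times\dots\times B_{n_k}$.
\end{corollary}

\noindent{\bf High-Velocity Limit and Unique Reconstruction:} Here we assume that all $V_\ell^{\rm lr}=0$. Let $\kappa_+$ be an ordering of the $N$ single particles and $\kappa_-$ the reverse ordering. Then $E^{\kappa_\pm}$ is the finite-dimensional space $F_\pm$ of parallel sections over $\Omega_\pm:=\Omega_{\kappa_\pm}$. We consider the block $S_0=(W^+_{\kappa_+})^*W^-_{\kappa_-}$ of $S$. For a unit vector $\omega\in\Omega_+$, let $X(\omega)=\{x:x+\R\omega\subset X_\circ\}$. For $x\in X(\omega)$, parallel transport along $x+\R\omega$ defines a unitary map ${\rm Hol}_\omega(x):F_-\to F_+$, which is locally constant in $x$. The next two theorems are proved in Section \ref{inv}.

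\begin{theorem}[Reconstruction Formula]\label{hv}
Every $x_0\in X(\omega)$ has a neighborhood $\mathcal N$ such that, for all $\phi\in C_0^\infty(\mathcal N,F_-)$ and $\psi\in C_0^\infty(\mathcal N,F_+)$, as $v\to\infty$,
$$
\big(S_0e^{iv\omega\cdot x}\phi,e^{iv\omega\cdot x}\psi\big)
=\Big({\rm Hol}_\omega(x_0)\Big[1-\frac i{2v}\sum_\ell\int_\R V_\ell\big(L_\ell(x+\tau\omega)\big)d\tau\Big]\phi,\psi\Big)+o(1/v).
$$
\end{theorem}

\begin{theorem}\label{uniq}
Suppose that the masses are known. Then $S_0$, given in arbitrary orthonormal bases of $F_\pm$, determines the representation $\rho$ of $P_N$ up to unitary equivalence, and it determines every $V_\ell$ almost everywhere.
\end{theorem}

\subsection{Notation}

We write $\jb x=(1+|x|^2)^{1/2}$, $\nabla^\ell=\pi^\ell\nabla$, and $m''$ for the Hessian of $m$. The value of a form $B$ at $u$ is $B[u]$. The relation $u(t)\sim u'(t)$ means that $\|u(t)-u'(t)\|\to0$ as $t\to+\infty$. We denote by $\cG$ the space of real functions $g(\lambda)=\int\hat g(u)e^{iu\lambda}du$ with $\hat g\in C_0^\infty(\R)$.

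A smooth real function $m$ is \emph{adapted} to $a$, with radius $R>0$, if $\nabla^\ell m(x)=0$ whenever $\ell\in a$ and $|x^\ell|<R$. When $a$ is not mentioned, $a=a_{\max}$.

Complex conjugation reverses time and replaces $E$ by the conjugate bundle. It is therefore enough to prove Theorem \ref{main} for $t\to+\infty$.

\section{The Configuration Space}

\subsection{The Cone Gauge}

Let $b\subsetneq a$. A \emph{$b$-cone} in $X^a$ is an open convex cone $\Omega\subset X^a$ that meets $X_b$ and does not meet $X_\ell$ for any $\ell\in a\setminus b$. The sets $\Omega_\kappa$ are examples. Every $z\in X^a\setminus\{0\}$ lies in a $b$-cone with $b=\{\ell\in a:L_\ell z=0\}$, namely
\begin{equation}\label{Omz}
\Omega_z=\{x\in X^a:\operatorname{Re}(L_\ell x\,\overline{L_\ell z})>0\text{ for all }\ell\in a\setminus b\}.
\end{equation}

\begin{lemma}[The Cone Gauge]\label{cone}
Let $E'$ be a flat Hermitian bundle over $X^a_\circ$ and let $\Omega$ be a $b$-cone. There is a canonical flat Hermitian bundle $E^\Omega$ over $X^b_\circ$ such that $E'=(\pi^b)^*E^\Omega$ over $\Omega\cap X^a_\circ$. If $\Omega'\subset\Omega$ is another $b$-cone, there is a flat unitary isomorphism $E^\Omega\to E^{\Omega'}$ that is compatible with these identifications.
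\end{lemma}
\proof Take $z\in\Omega\cap X_b$. For $y\in X^b_\circ$, the slice $\Omega\cap(y+X_b)$ contains $y+\tau z$ for large $\tau$. It is convex and is contained in $X^a_\circ$. Let $E^\Omega_y$ be the space of parallel sections of $E'$ over this slice. Evaluation at any point $x$ of the slice is a unitary map $E^\Omega_y\to E'_x$.

If $\mathcal B\subset X^b_\circ$ is a ball, then $\Omega\cap(\pi^b)^{-1}\mathcal B$ is a convex subset of $X^a_\circ$, so $E'$ has a parallel orthonormal frame there. These frames define the flat structure of $E^\Omega$, and evaluation preserves it. The map $E^\Omega\to E^{\Omega'}$ is restriction to the smaller slices. \bull

For a cone in $X$ we define $H^\Omega$ and $J_\Omega$ in the same way as $H^\kappa$ and $J_\kappa$.

\subsection{Convex Functions}

The following construction is a variant of those in \cite{Gr,De,Ya}. Let $b\vee\ell$ be the finest decomposition containing $b$ and $\ell$. Choose $C_0$ such that $|x^{b\vee\ell}|\le C_0(|x^b|+|x^\ell|)$ for all $b$, $\ell$ and $x$. Choose constants $c_b$ with $c_\emptyset=0$ and
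\begin{equation}\label{cb}
c_{b'}>c_b+C_0^2(\sqrt{c_b}+2)^2\qquad\text{for }b\subsetneq b'.
\end{equation}
For $b\subset a$, let $Y^a_b$ be the set of $x\in X$ at which $b$ maximizes $c_b-|x^b|^2$ among all decompositions contained in $a$. For fixed $a$ these sets partition $X$ up to a null set, and $|x^b|^2\le c_b$ on $Y_b^a$. Fix an even function $0\le\eta\in C_0^\infty(X)$ with integral one, supported in the unit ball. For $T\ge1$ define
$$
q^a_b=\eta*\one_{Y^a_b},\qquad \tilde r^a_T=\max_{b\subset a}\big(T^2+c_b+|x^a-x^b|^2\big)^{1/2},\qquad r^a_T=\eta*\tilde r^a_T,\qquad r^a=r^a_1,
$$
and $G^a=\sum_{b\subset a}q^a_b\,(\pi^a-\pi^b)$. All of these depend only on $x^a$. Moreover $\sum_bq_b^a=1$ and $0\le G^a\le1$.

\begin{lemma}\label{convex}
Put $\jb{x^a}_T=(T^2+|x^a|^2)^{1/2}$. The following hold, with constants independent of $T$.
\begin{enumerate}
\item[(i)] $r_T^a$ is adapted to $a$ with radius $1$, and $r_T^a\ge|x^a|$.
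\item[(ii)] $|\nabla r^a_T|\le\min(1,C\jb{x^a}/T)$, $|\nabla^\ell r_T^a|\le C\jb{x^\ell}/T$ for $\ell\in a$, and $|\partial^\beta r^a_T|\le C_\beta\jb{x^a}_T^{-1}$ for $|\beta|\ge2$.
\item[(iii)] $(r^a_T)''\ge cT^2\jb{x^a}_T^{-3}\,G^a$, with $c>0$.
\item[(iv)] $r^a-x\cdot\nabla r^a$, $(r^a)''x$ and $x\cdot(r^a)''x$ are bounded together with all their derivatives.
\end{enumerate}
\end{lemma}
\proof (i) Let $x\in Y^a_b$, $\ell\in a$ and $|x^\ell|<2$. If $\ell\notin b$, then \eqref{cb} gives $c_{b\vee\ell}-|x^{b\vee\ell}|^2>c_b$, which contradicts maximality. Hence for $|x^\ell|<2$ only the $b$ that contain $\ell$ contribute, and $\tilde r_T^a$ is independent of $x^\ell$. The lower bound follows from $\tilde r^a_T\ge|x^a|$ and Jensen's inequality.

(ii) Almost everywhere on $Y^a_b$ we have $\nabla\tilde r_T^a=(x^a-x^b)/\tilde r^a_T$, and $x^b$ is bounded there. This gives the first two bounds. The third follows from $\tilde r^a_T=\jb{x^a}_T+O(\jb{x^a}_T^{-1})$, where in the remainder we let the derivatives fall on $\eta$.

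(iii) The function $\tilde r^a_T$ is convex, so its distributional Hessian dominates its absolutely continuous part. On $Y^a_b$ that part is at least $T^2(\tilde r^a_T)^{-3}(\pi^a-\pi^b)$.

(iv) With $\tilde r=\tilde r_1^a$,
$$
e:=r^a-x\cdot\nabla r^a=\eta*(\tilde r-x\cdot\nabla\tilde r)-\operatorname{div}(x\eta)*\tilde r .
$$
On $Y^a_b$ we have $\tilde r-x\cdot\nabla\tilde r=(1+c_b)/\tilde r$. The function $\operatorname{div}(x\eta)$ is even and has integral zero, and $\tilde r=\jb{x^a}+O(\jb{x^a}^{-1})$. Hence $e$ and all its derivatives are $O(\jb{x^a}^{-1})$. Now use $(r^a)''x=-\nabla e$ and $x\cdot(r^a)''x=-x^a\cdot\nabla e$. \bull

\begin{lemma}\label{bump}
Let $\Gamma\subset X$ be compact and let $\mathcal N\supset\Gamma$ be open. There is an adapted $m\in C_0^\infty(\mathcal N)$ that equals $1$ near $\Gamma$. The adapted functions in $C_0^\infty(X)$ are uniformly dense in the real continuous functions that vanish at infinity.
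\end{lemma}
\proof Let $z\in\Gamma$ and $a=\{\ell:L_\ell z=0\}$. Put $m_z(x)=\chi_1((x_a-z)/\epsilon)\,\chi_2(r^a(x/\epsilon))$, where $\chi_1$ and $\chi_2$ are compactly supported and equal to $1$ near $0$ and near $r^a(0)$, respectively. This function is adapted to $a$ and is supported within distance $C\epsilon$ of $z$. For small $\epsilon$ it vanishes near $X_\ell$ for all $\ell\notin a$, and so it is adapted. Take $m=1-\prod(1-m_{z})$, with finitely many $z$. The density follows from the Stone--Weierstrass theorem, because the adapted functions form an algebra. \bull

\section{The Hamiltonian}\label{ham}

Let $E'$ be a flat Hermitian bundle over $X^a_\circ$. We use two kinds of Hamiltonians. The first is $H^a(E')$, which includes $H$. The second is
\begin{equation}\label{model}
H^a(E')\otimes1+1\otimes p_a^2+W(t,x),\qquad|\partial_x^\beta W(t,x)|\le C_\beta t^{-\mu-|\beta|},\quad t\ge1,
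\end{equation}
with $W$ real and smooth. It acts on sections of $(\pi^a)^*E'$ over $X^a_\circ\times X_a$. In both cases we write the Hamiltonian as $p^2+V$ and the propagator as $U(t)$, and we put $\psi(t)=U(t)\psi$. We say that $\psi$ is \emph{slow} if
$$
\one(|x^a|>\epsilon t)\,\psi(t)\sim0\qquad\text{for every }\epsilon>0 .
$$

Let $\cD$ be the space of smooth compactly supported sections. Let $\cQ$ be its closure in the norm $\|u\|_\cQ^2=\|u\|^2+\|pu\|^2$, and let $\cQ_1=\{u\in\cQ:|x|u\in L^2\}$. The space $\cD$ is dense in $\cQ_1$ as well. For a form $B$, the notation $B=O(\epsilon)$ means that $\|B\|_{\cQ\to\cQ^*}\le C\epsilon$.

By the diamagnetic inequality $|\nabla|u||\le|pu|$, and since $\nu<2$, each $V_\ell$ is form bounded with relative bound zero. Thus $\cQ$ is the form domain, and the operator domain consists of those $u\in\cQ$ for which $(p^2+V)u\in L^2$ in the sense of distributions off the collision planes. The same inequality shows that bounded sets of $\cQ$ are bounded in some $L^q$, $q>2$. Together with Rellich's theorem away from the collision planes, this proves that $\one(|x|\le R):\cQ\to L^2$ is compact.

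The operators $U(t)$ and $U(t)^*$ are bounded on $\cQ$, uniformly in $t$. In the case \eqref{model} this follows from Gronwall's inequality, because $i[W,p^2]=O(t^{-1-\mu})$. Since $[p^2,\jb x]$ is bounded from $\cQ$ to $L^2$, a solution that starts in $\cQ_1$ is continuous in $\cQ_1$, and
\begin{equation}\label{maxv}
\|\jb x\psi(t)\|\le C_\psi(1+|t|).
\end{equation}

We write $\D=\partial_t+i[p^2+V,\,\cdot\,]$. The space $\cD$ is a form core, but in general it is not an operator core. Commutators computed on $\cD$ therefore need a justification. We call
$$
A(t)=\tfrac12(Z\cdot p+p\cdot Z)+h
$$
\emph{tangential} if $Z$ and $h$ are real and smooth in $(t,x)$ and, locally uniformly in $t$:
\begin{itemize}
\item $Z$, $\partial_tZ$ and $\nabla h$ are bounded with all their $x$-derivatives, and $|\partial_th|\le C\jb x$;
\item for some $R>0$, $\pi^\ell Z=0$ whenever $\ell\in a$ and $|x^\ell|<R$.
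\end{itemize}

\begin{lemma}\label{heis}
Let $A$ be tangential.
\begin{enumerate}
\item[(i)] $A$ is essentially self-adjoint on $\cD$, and $e^{iuA}$ preserves $\cD$, $\cQ$ and $\cQ_1$. If $\|[p,A]\|_{\cQ\to L^2}\le c$, then $\|e^{iuA}\|_{\cQ\to\cQ}\le e^{c|u|}$.
\item[(ii)] The form $\D A$, computed on $\cD$, extends continuously to $\cQ_1$. For $R$ bounded away from zero,
\begin{equation}\label{VA}
i[V_\ell,A]=O\Big(\sup_{|x^\ell|\ge R}|x^\ell|^{-1-\mu}\big(|\pi^\ell Z|+|\nabla Z|\big)\Big).
\end{equation}
\item[(iii)] Let $\Phi=A$, or let $\Phi=f(A)$ with $f'\in\cG$. For $\phi,\psi\in\cQ_1$ we have $\frac d{dt}(\Phi\psi(t),\phi(t))=((\D\Phi)\psi(t),\phi(t))$, where
\begin{equation}\label{Df}
\D f(A)=\int du\,\widehat{f'}(u)\int_0^1d\theta\;e^{i\theta uA}(\D A)e^{i(1-\theta)uA}.
\end{equation}
\end{enumerate}
\end{lemma}
\proof (i) The flow of $Z$ is complete, and it keeps $x^\ell$ constant when $|x^\ell|<R$. So it preserves the complement of the collision planes. Parallel transport along the flow, multiplied by the square root of the Jacobian and by a phase, is a unitary group that preserves $\cD$ and whose generator equals $A$ there. An invariant dense domain is a core. The bounds in $\cQ$ and $\cQ_1$ follow from Gronwall's inequality.

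(ii) For $\phi\in\cD$ we have $i[V_\ell,A][\phi]=\int V_\ell\operatorname{div}(Z|\phi|^2)$. Since $V_\ell$ depends only on $x^\ell$, we can replace $Z$ by $\pi^\ell Z$, which vanishes for $|x^\ell|<R$. We estimate the term with $V^{\rm sr}_\ell$ directly, and we integrate by parts in the term with $V_\ell^{\rm lr}$. This gives \eqref{VA}. The other terms of $\D A$ are clearly continuous on $\cQ_1$.

(iii) The identity $\D e^{iuA}=iu\int_0^1e^{i\theta uA}(\D A)e^{i(1-\theta)uA}d\theta$ holds between forms on $\cD$. By (i) and (ii) it extends to $\cQ_1$. The solutions are continuous in $\cQ_1$ and continuously differentiable in $\cQ^*$, and $e^{\pm iuA}$ is bounded on $\cQ$. Hence the derivative formula holds for $\Phi=e^{iuA}$. We integrate it in $t$ and apply it to $(e^{iuA}-1)/(iu)$. Letting $u\to0$ gives the case $\Phi=A$. Integrating against $\widehat{f'}(u)$ gives the case $\Phi=f(A)$. \bull

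Our basic tangential operators are $\gamma=\D s=\partial_ts+p\cdot\nabla s+\nabla s\cdot p$, with $s(t,\cdot)$ adapted. Since the connection is flat, the usual local computation gives
\begin{equation}\label{D2}
\D\gamma=\partial_t^2s+2(p\cdot\nabla\partial_ts+\nabla\partial_ts\cdot p)+4p\cdot s''p-\Delta^2s+i[V,\gamma].
\end{equation}
If $s=t^\delta r(y)$ with $y=x/t^\delta$, and $\Lambda_\delta=2p-\delta x/t$, this becomes
\begin{equation}\label{D2s}
\D\gamma=t^{-\delta}\Lambda_\delta\cdot r''(y)\Lambda_\delta+\delta(\delta-1)t^{\delta-2}(r-y\cdot\nabla r)(y)-t^{-3\delta}(\Delta^2r)(y)+i[V,\gamma].
\end{equation}

\section{States of Zero Velocity}

In this section $H^a=H^a(E')$, with $a$ and $E'$ arbitrary.

\begin{prop}\label{slow}
The slow vectors of $H^a$ are exactly the vectors in $\cH_{\rm pp}(H^a)$.
\end{prop}

The proof rests on a Mourre-type estimate. We use induction on the clusters, as in \cite{FH}, and Graf's vector field in place of the dilations, as in \cite{Gri}. For $R\ge1$ let
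$$
B^a_R=p\cdot G^a(x/R)\,p\ge0 .
$$

\begin{lemma}\label{virial}
If $\psi$ is slow and lies in the domain of $H^a$, then, with $C$ independent of $R$ and $\psi$,
$$
\limsup_{\Theta\to\infty}\frac1\Theta\int_0^\Theta B_R^a[\psi(t)]\,dt\le CR^{-\mu}\|\psi\|_\cQ^2 .
$$
\end{lemma}
\proof Take $s(x)=R\,r^a_T(x/R)$ with $T=\Theta/R$, and $\gamma=\D s$. By Lemma \ref{convex}, $|\Delta^2s|\le CR^{-2}/\Theta$, $|s''|\le C/\Theta$, and $|\nabla^\ell s|\le C|x^\ell|/\Theta$. Hence \eqref{VA} and \eqref{D2} give
$$
\D\gamma\ge\frac c\Theta\,p\cdot\one(|x|\le\Theta)G^a(x/R)\,p+O(R^{-\mu}/\Theta).
$$
We integrate over $[0,\Theta]$; by density this is allowed for $\psi\in\cQ$. The boundary terms are bounded by $C\|\psi\|_\cQ\||\nabla s|\psi(t)\|$, $t=0,\Theta$. They tend to zero, because $|\nabla s|\le\min(1,C(R+|x|)/\Theta)$ and $\psi$ is slow.

It remains to remove the cutoff. Let $\chi=\chi_0(|x|/\Theta)$, where $\chi_0=0$ on $[0,1/2]$ and $\chi_0=1$ on $[1,\infty)$. Then
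$$
\|p\chi\psi(t)\|^2\le C\big(\|\chi\psi(t)\|\,\|H^a\psi\|+\|\chi\psi(t)\|^2+\Theta^{-2}\|\psi\|^2\big).
$$
The right side tends to zero uniformly for $0\le t\le\Theta$. \bull

If $a\neq\emptyset$, we fix a finite cover of $X^a\setminus\{0\}$ by cones $\Omega_i$ of the form \eqref{Omz}, with decompositions $b_i\subsetneq a$. Put $H_i=H^{b_i}(E^{\Omega_i})$. We define countable sets inductively by
$$
\mathcal T'(H^a)=\bigcup_i\mathcal T(H_i),\qquad\mathcal T(H^a)=\mathcal T'(H^a)\cup\{\text{eigenvalues of }H^a\},
$$
with $\mathcal T'=\emptyset$ when $a=\emptyset$.

\begin{lemma}\label{weyl}
Suppose that $\|u_n\|=1$, $\|(H^a-\lambda)u_n\|\to0$ and $\limsup B^a_R[u_n]\le\beta$. Then there is a $\tau\in\mathcal T(H^a)$ with $0\le\lambda-\tau\le\beta$. If $u_n\to0$ weakly, we can take $\tau\in\mathcal T'(H^a)$.
\end{lemma}
\proof If $u_n$ does not tend weakly to zero, then $\lambda$ is an eigenvalue and we take $\tau=\lambda$. This covers $a=\emptyset$. We proceed by induction on $a$, and we suppose that $u_n\to0$ weakly.

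The sequence is bounded in $\cQ$. By local compactness there are $R_n\to\infty$ with $\one(|x|\le2R_n)u_n\to0$. Choose a smooth partition $\chi_0^2+\sum_i\chi_i^2=1$ such that $\chi_0$ is supported in $|x|\le2$, and the $\chi_i$ vanish for $|x|\le1$, are homogeneous of degree zero for $|x|\ge2$, and have support in $\Omega_i$. Put $u_{n,i}=\chi_i(x/R_n)u_n$. The derivatives of the cutoffs tend to zero uniformly, so
$$
\sum_i\|u_{n,i}\|^2\to1,\qquad(H^a-\lambda)u_{n,i}\to0,\qquad\sum_iB_R^a[u_{n,i}]\le\beta+o(1).
$$

On $\supp u_{n,i}$ we have $|x^\ell|\ge cR_n$ for all $\ell\in a\setminus b_i$. The corresponding potentials therefore tend to zero uniformly there. Moreover, for large $n$, only decompositions $b\subset b_i$ can be maximizers near $x/R$, and so $G^a(x/R)=(\pi^a-\pi^{b_i})+G^{b_i}(x/R)$.

We now pass to the gauge of Lemma \ref{cone} and take the Fourier transform in $x^a-x^{b_i}$. If $M_n\to\infty$ slowly enough, we obtain
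$$
\sum_i\int\Big(|\xi|^2\|\hat u_{n,i}(\xi)\|^2+B^{b_i}_R[\hat u_{n,i}(\xi)]+M_n\|(H_i+|\xi|^2-\lambda)\hat u_{n,i}(\xi)\|^2\Big)d\xi\le\beta+o(1).
$$
Hence there are $i_n$, $\xi_n$ and unit vectors $v_n$ such that
$$
|\xi_n|^2+B_R^{b_{i_n}}[v_n]+M_n\|(H_{i_n}+|\xi_n|^2-\lambda)v_n\|^2\le\beta+o(1).
$$
Along a subsequence, $i_n=i$ and $|\xi_n|^2\to\lambda'\ge0$. The induction hypothesis gives $\tau\in\mathcal T(H_i)$ with $0\le\lambda-\lambda'-\tau\le\beta-\lambda'$. \bull

\noindent{\bf Proof of Proposition \ref{slow}:} The slow vectors form a closed subspace that contains the eigenvectors. It is invariant under $e^{-itH^a}$ for all real $t$, so it reduces $H^a$.

We first show by induction that $\mathcal T=\mathcal T(H^a)$ is closed. Let $\lambda$ be a limit of distinct eigenvalues, with unit eigenvectors $u_n$. Then $u_n\to0$ weakly, and $B^a_R[u_n]\le CR^{-\mu}$ by Lemma \ref{virial}. By Lemma \ref{weyl}, $\operatorname{dist}(\lambda,\mathcal T')\le CR^{-\mu}$ for every $R$. As $\mathcal T'$ is closed by the induction hypothesis, $\lambda\in\mathcal T'$.

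Now let $d=\operatorname{dist}(\lambda,\mathcal T)>0$. Choose $R$ so that the bound in Lemma \ref{virial} is at most $\frac d4\|\psi\|^2$ whenever $\psi$ has spectral support in $[\lambda-1,\lambda+1]$. By Lemma \ref{weyl}, there is a smaller interval around $\lambda$ on whose spectral subspace $B_R^a\ge d/2$. That subspace contains no non-zero slow vector. The spectral measure of a slow vector is therefore carried by the countable set $\mathcal T$. \bull

\section{Propagation Estimates}

\subsection{Estimates I. The Asymptotic Velocity}

Let $\Omega$ be an $a$-cone in $X$ and let $\chi\in C_0^\infty(\Omega)$ be real. We put
\begin{equation}\label{Wt}
W(t,x)=\chi(x/t)I_a(x),
\end{equation}
which satisfies the bounds in \eqref{model}. We write $U_1(t)=e^{-itH}$, and we let $U_2(t)$ be the propagator of \eqref{model} with $E'=E^\Omega$ and this $W$.

\begin{lemma}\label{DS}
Let $m\in C_0^\infty(X)$ be adapted. Then $U_1^*m(x/t)U_1$ has a strong limit as $t\to\infty$. If $\chi=1$ near $\supp m$, the same is true of $U_2^*J_\Omega^*m(x/t)U_1$ and of $U_1^*m(x/t)J_\Omega U_2$.
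\end{lemma}
\proof Let $r(y)=\epsilon\,r^{a_{\max}}(y/\epsilon)$. We apply \eqref{D2s} with $\delta=1$. The operator $\gamma$ is uniformly bounded from $\cQ$ to $L^2$, and by \eqref{VA},
$$
\D\gamma=B_t+O(t^{-1-\mu}),\qquad B_t=t^{-1}\Lambda_1\cdot r''(x/t)\Lambda_1\ge0 .
$$
Hence, for both propagators,
\begin{equation}\label{graf}
\int_1^\infty B_t[\psi(t)]\,dt\le C\|\psi\|_\cQ^2 .
\end{equation}
Fix $\epsilon$ so small that $\pi^b\nabla m=0$ near $\supp q_b^{a_{\max}}(\cdot/\epsilon)$ for every $b$. This is possible because $|y^b|\le C\epsilon$ on that support, and $X^b$ is spanned by the $X^\ell$, $\ell\in b$. There we have $m''=\pi_bm''\pi_b$. Since $m$ has compact support, Lemma \ref{convex}(iii) and the Schwarz inequality give
\begin{equation}\label{dom}
t^{-1}\big|(m''(x/t)\Lambda_1u,\Lambda_1u')\big|\le CB_t[u]^{1/2}B_t[u']^{1/2}.
\end{equation}

We treat the second limit; the other two are obtained in the same way. Let $M=\D(t\,m(x/t))$. By \eqref{D2s}, $\D M=t^{-1}\Lambda_1\cdot m''(x/t)\Lambda_1+O(t^{-1-\mu})$. The operators $M$ and $e^{iuM}-1$ are supported in $t\supp m$. Near that set $J_\Omega$ identifies the two bundles, and the two Hamiltonians differ by the function $\sum_{\ell\notin a}V^{\rm sr}_\ell$, which is bounded by $Ct^{-1-\mu}$ there. The proof of Lemma \ref{heis}(iii) therefore applies to $F(t)=U_2^*J_\Omega^*MU_1\psi$, $\psi\in\cQ_1$. By \eqref{graf} and \eqref{dom}, for $\phi\in\cQ_1$ and $t'>t$,
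$$
|(F(t')-F(t),\phi)|\le C\|\phi\|_\cQ\Big[\Big(\int_t^\infty B_\tau[U_1(\tau)\psi]\,d\tau\Big)^{1/2}+t^{-\mu}\|\psi\|_\cQ\Big].
$$
Thus $F(t)$ converges in $\cQ^*$.

Let $F_0(t)=U_2^*J_\Omega^*m(x/t)U_1\psi$. Then $\frac d{dt}(tF_0(t))-F(t)$ has norm at most $Ct^{-\mu}$. Hence $F_0(t)$ also converges in $\cQ^*$. It is bounded in $\cQ$, so it converges in $L^2$. The general case follows by density. \bull

By Lemmas \ref{bump} and \ref{DS}, the limit of $U_1^*m(x/t)U_1$ exists for every continuous $m$ that vanishes at infinity. It defines a $*$-homomorphism, which is non-degenerate by \eqref{maxv}. So there is an $X$-valued vector $P$ of commuting self-adjoint operators, the \emph{asymptotic velocity}, such that
\begin{equation}\label{P}
m(P)=\slim_{t\to\infty}e^{itH}m(x/t)e^{-itH}
\end{equation}
for all bounded continuous $m$. By Proposition \ref{slow},
\begin{equation}\label{P0}
\Ran\one_{\{0\}}(P)=\cH_{\rm pp}(H).
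\end{equation}

\subsection{Estimates II. The Long-Range Potentials}\label{long}

Let $U_3(t)$ be defined as $U_2(t)$, with $W_3=W(t,x_a)$ in place of $W_2=W(t,x)$. This evolution is a tensor product of an internal and an external one.

\begin{prop}\label{der}
Let $\{j,k\}=\{2,3\}$. If $\psi$ is slow for $U_j$, then $U_k(t)^*U_j(t)\psi$ converges as $t\to\infty$.
\end{prop}

There is nothing to prove if all $V_\ell^{\rm lr}=0$. We assume therefore that $\sqrt3-1<\mu<1$. Then
$$
\delta:=\frac2{2+\mu}\in\Big(\frac23,\mu\Big),\qquad\sigma:=\min\{\mu-\delta,\;2\mu-1,\;3(\mu+\delta)-4\}>0 .
$$
As in \cite{De}, we measure the size of the clusters by $s=t^\delta r^a(x/t^\delta)$. Then $|x^a|\le s\le|x^a|+Ct^\delta$, and $\gamma=\D s$ is uniformly bounded from $\cQ$ to $L^2$. Since $\delta(1+\mu)=2-\delta$, Eqs. \eqref{VA} and \eqref{D2s} give, for both propagators,
\begin{equation}\label{Dg}
\D\gamma=Q_t+O(t^{\delta-2}),\qquad Q_t=t^{-\delta}\Lambda_\delta\cdot(r^a)''(x/t^\delta)\Lambda_\delta\ge0 .
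\end{equation}

\begin{lemma}\label{gam}
If $\psi$ is slow, then $\liminf_{t\to\infty}\|\gamma(\gamma+i)^{-1}\psi(t)\|=0$.
\end{lemma}
\proof Let $L=\epsilon\Theta$ and $\varphi=\vartheta(s/L)$, where $\vartheta=2+\arctan$. The operator $\varphi\gamma\varphi$ is tangential. With $\varphi_1=L^{-1}\vartheta'(s/L)$ we have $\D\varphi=\frac12(\varphi_1\gamma+\gamma\varphi_1)$, and hence
$$
\D(\varphi\gamma\varphi)=\varphi(\D\gamma)\varphi+2\gamma\varphi\varphi_1\gamma+O(L^{-2}).
$$
We integrate over $[\Theta,2\Theta]$ and use \eqref{Dg}. For every $\psi'\in\cQ_1$ this gives
$$
\limsup_{\Theta\to\infty}\frac1\Theta\int_\Theta^{2\Theta}\|\one(s\le2L)\gamma\psi'(t)\|^2dt\le C\epsilon\|\psi'\|^2_\cQ ,
$$
with $C$ independent of $\epsilon$. Let $\zeta=\zeta_0(s/L)$, where $0\le\zeta_0\le1$, $\zeta_0=1$ on $[0,1]$ and $\zeta_0=0$ on $[2,\infty)$. Then
$$
\|\gamma(\gamma+i)^{-1}\psi(t)\|\le\|(1-\zeta)\psi(t)\|+\|\psi-\psi'\|+\|\zeta\gamma\psi'(t)\|+CL^{-1}\|\psi'\|.
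$$
The first term on the right tends to zero uniformly on $[\Theta,2\Theta]$, because $\psi$ is slow. So the lower limit is at most $\|\psi-\psi'\|+C\sqrt\epsilon\|\psi'\|_\cQ$. Let $\epsilon\to0$, and then $\psi'\to\psi$. \bull

Let $w$ be a smooth concave function on $[1,\infty)$ such that
\begin{equation}\label{w}
0\le w\le t^{1-\mu},\qquad0\le w'\le t^{-\mu},\qquad|w''|\le C_1t^{-1-\mu}.
\end{equation}
We introduce the tangential operator $K=w's-w\gamma$. Since $\D K=w''s-w\D\gamma$,
\begin{equation}\label{DK}
\D K=-B+O(t^{-1-\sigma}),\qquad B=|w''|\,s+wQ_t\ge0 .
\end{equation}

\begin{lemma}\label{expand}
If $f'=g_1g_2$ with $g_1,g_2\in\cG$, then
$$
\D f(K)=-\tfrac12\big(g_1(K)Bg_2(K)+g_2(K)Bg_1(K)\big)+O(t^{-1-\sigma}).
$$
The error is uniform over all $w$ that satisfy \eqref{w} and over all simultaneous translates of $f,g_1,g_2$.
\end{lemma}
\proof Put $\epsilon_t=t^{1-\mu-\delta}\le1$. Let $\mathcal A$ be the class of operators $\sum_{|\beta|,|\beta'|\le1}p^\beta g_{\beta\beta'}p^{\beta'}$ whose scalar coefficients have $x$-derivatives of order $n$ bounded by $C_nt^{-n\delta}$, for all $n\ge0$. They are uniformly bounded forms on $\cQ$. By Lemma \ref{convex}, $wQ_t\in\epsilon_t\mathcal A$.

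The operator $K$ has $Z=-2w\nabla s$ and $h=w's-w\partial_ts$. For a function $g$,
$$
i[K,g]=Z\cdot\nabla g,\qquad i[K,p_n]=-\tfrac12(\partial_nZ\cdot p+p\cdot\partial_nZ)-\partial_nh .
$$
Here $|Z|\le2\epsilon_tt^\delta$, $|\nabla Z|\le C\epsilon_t$ and $|\nabla h|\le Ct^{-\mu}\le C\epsilon_t$, and each further derivative gains a factor $t^{-\delta}$. Hence $[K,\mathcal A]\subset\epsilon_t\mathcal A$. By Lemma \ref{heis}(i), $e^{ivK}$ is uniformly bounded on $\cQ$ for $v$ in a bounded set.

We have $\epsilon_t^3\le t^{-1-\sigma}$ and $|w''|\,\|[K,s]\|\le Ct^{-2\mu}$. Taylor's formula therefore gives, for bounded $v$,
$$
B(v):=e^{ivK}Be^{-ivK}=B+v\,i[K,wQ_t]+O(t^{-1-\sigma}).
$$
For $u=u_1+u_2$ and $v=(u_1-u_2)/2$ we have $e^{iu_1K}Be^{iu_2K}=e^{iuK/2}B(v)e^{iuK/2}$. The term linear in $v$ cancels when we symmetrize:
\begin{equation}\label{sym}
\tfrac12\big(e^{iu_1K}Be^{iu_2K}+e^{iu_2K}Be^{iu_1K}\big)=e^{iuK/2}Be^{iuK/2}+O(t^{-1-\sigma}).
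\end{equation}
By \eqref{Df}, \eqref{DK}, \eqref{sym} and the symmetry $\theta\mapsto1-\theta$,
$$
\D f(K)=-\int\widehat{f'}(u)\,e^{iuK/2}Be^{iuK/2}\,du+O(t^{-1-\sigma}).
$$
Integrating \eqref{sym} against $\hat g_1(u_1)\hat g_2(u_2)$ gives the same integral, because $\widehat{f'}=\hat g_1*\hat g_2$. The constants depend on the $g_n$ only through the supports and the $L^1$ norms of the $\hat g_n$, which do not change under translations. \bull

\noindent{\bf Proof of Proposition \ref{der}:} We write $K_t$ for the operator $K$ with $w=t^{1-\mu}$.

\medskip\noindent{\bf Step 1. The limit with a cutoff.} Let $g\in\cG$. Lemma \ref{expand} with $f'=g^2$ gives, for both propagators and all $\phi\in\cQ_1$,
\begin{equation}\label{kato}
\int_1^\infty B[g(K_t)\phi(t)]\,dt\le C\|\phi\|_\cQ^2 .
\end{equation}
The same holds for $g'$. The derivative of $U_k^*g(K_t)^2U_j$ is $U_k^*\big[\D_jg(K_t)^2+i(W_k-W_j)g(K_t)^2\big]U_j$, where $\D_j$ refers to $U_j$. We have
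$$
|W_k-W_j|\le Ct^{-1-\mu}|x^a|\le C|w''|s,\qquad\|[W_k-W_j,g(K_t)]\|\le C\|[W_k-W_j,K_t]\|\le Ct^{-2\mu}.
$$
By Lemma \ref{expand}, the operator in square brackets equals
$$
-g(K_t)Bg'(K_t)-g'(K_t)Bg(K_t)+ig(K_t)(W_k-W_j)g(K_t)+O(t^{-1-\sigma}).
$$
By \eqref{kato} and the Schwarz inequality, $U_k^*g(K_t)^2U_j\phi$ converges in $\cQ^*$ for $\phi\in\cQ_1$. It is bounded in $\cQ$, so it converges in $L^2$. By density, $U_k^*g(K_t)^2U_j$ converges strongly.

\medskip\noindent{\bf Step 2. Removal of the cutoff.} We claim that, for slow $\psi$ and $\psi(t)=U_j(t)\psi$,
\begin{equation}\label{tight}
\lim_{M\to\infty}\limsup_{t\to\infty}\|\one(|K_t|\ge M)\psi(t)\|=0 .
\end{equation}
Given this, we apply Step 1 to $g(\cdot/M)$, where $g(0)=1$, and let $M\to\infty$. This shows that $U_k^*U_j\psi$ is Cauchy.

To prove \eqref{tight}, take $f$ with $f'=g^2$, $g\in\cG$, $f(-\infty)=0$ and $f(+\infty)=1$. Since $g$ is analytic, $0<f(0)<1$. By Lemma \ref{expand}, for $t\ge T$, $M\in\R$ and any $w$ as in \eqref{w},
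\begin{equation}\label{mono}
f(K(t)+M)[\psi(t)]\le f(K(T)+M)[\psi(T)]+e(T),
\end{equation}
where $e(T)\to0$ does not depend on $t$, $M$ or $w$. Indeed, for $\psi\in\cQ_1$ we can take $e(T)=CT^{-\sigma}\|\psi\|^2_\cQ$, and the general case follows by density because $0\le f\le1$.

For the upper tail we take $w=t^{1-\mu}$ and use $f(K_t-M)\ge f(0)\one(K_t\ge M)$. In \eqref{mono}, with $-M$ in place of $M$, we let $t\to\infty$, then $M\to\infty$, and finally $T\to\infty$.

For the lower tail we take $w(1)=1$ and $w'(t)=(1-\mu)t^{-\mu}\zeta_0(t/T)$, with $\zeta_0$ non-increasing and as in the proof of Lemma \ref{gam}. Then \eqref{w} holds uniformly in $T$. Moreover $K(T)=K_T$, and $K(t)=-w(2T)\gamma$ for $t\ge2T$. With $F=1-f$, Eq. \eqref{mono} reads
$$
F(K_T+M)[\psi(T)]\le F(M-w(2T)\gamma)[\psi(t)]+e(T),\qquad t\geq 2T.
$$
By Lemma \ref{gam}, the first term on the right tends to $F(M)\|\psi\|^2$ along a sequence $t\to\infty$. Hence
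$$
F(0)\limsup_{T\to\infty}\|\one(K_T\le-M)\psi(T)\|^2\le F(M)\|\psi\|^2,
$$
and the right side tends to zero as $M\to\infty$. \bull

\section{Wave and Scattering Operators}\label{wavesec}

We first recall the one-body comparison with the Dollard dynamics; see \cite[Chapter 3]{DG}. Let $u(t)$ and $u_D(t)$ be the propagators in $L^2(X_a)$ of $p_a^2+W(t,x_a)$ and of $p_a^2+W(t,2tp_a)$. They coincide if $W=0$, and otherwise $\mu>1/2$. For either of them the Heisenberg derivative of $x_a-2tp_a$ has norm at most $Ct^{-\mu}$. So, for Schwartz initial data, $\|(x_a-2tp_a)\phi(t)\|\le Ct^{1-\mu}$. Furthermore,
$$
\|(W(t,x_a)-W(t,2tp_a))\phi(t)\|\le C\|\nabla W\|_\infty\|(x_a-2tp_a)\phi(t)\|+Ct\|W''\|_\infty\|\phi\|\le Ct^{-2\mu}.
$$
By Cook's argument, $u^*u_D$ and $u_D^*u$ converge strongly. Under $u_D(t)$, the distribution of $x_a/t$ converges to that of $2p_a$.

For an $a$-cone $\Omega$ we write $U_\Omega(t)=e^{-itH^\Omega}\otimes e^{-iS_a(t,p_a)}$. Let $\Gamma\subset\Omega\cap X_a$ be compact. We choose $\chi$ in \eqref{Wt} and, by Lemma \ref{bump}, an adapted $m\in C_0^\infty(\Omega)$, such that
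\begin{equation}\label{choice}
m=1\text{ near }\Gamma,\qquad\chi=1\text{ near }\supp m .
\end{equation}
On $\Ran\one_\Gamma(2p_a)$, the operators $u_D(t)$ and $e^{-iS_a(t,p_a)}$ differ by a unitary function of $p_a$ that does not depend on $t$.

\medskip\noindent{\bf\large Proof of Theorem \ref{main}}

\medskip\noindent{\bf Existence.} Let $\Omega=\Omega_\kappa$. By density it suffices to consider $\phi\in\cH_\kappa^+$ with $\phi=\one_\Gamma(2p_a)\phi$, where $\Gamma\subset O_\kappa$ is compact. Under $U_\Omega(t)\phi$, the variable $x/t$ concentrates on $\Gamma$. By the Dollard comparison, $U_\Omega(t)\phi\sim U_3(t)\phi_3$ for some $\phi_3$, and $\phi_3$ is slow. By Proposition \ref{der}, $U_3(t)\phi_3\sim U_2(t)\phi_2$ for some $\phi_2$. Hence
$$
e^{itH}J_\Omega U_\Omega(t)\phi\sim e^{itH}m(x/t)J_\Omega U_2(t)\phi_2 ,
$$
which converges by Lemma \ref{DS}. The limit has norm $\|\phi\|$, because the state concentrates in $\Omega$. The intertwining relation follows from $S_a(t+\tau,\xi)-S_a(t,\xi)\to\tau|\xi|^2$ for $\xi\in O_\kappa$.

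By \eqref{P}, $\Ran W_\kappa^+\subset\Ran\one_{O_\kappa}(P)$. The sets $O_\kappa$ and $\{0\}$ are pairwise disjoint. In view of \eqref{P0}, the summands in \eqref{AC} are orthogonal.

\medskip\noindent{\bf Completeness.} The set $X\setminus\{0\}$ is the union of the sets $\{z\in X_a:L_\ell z\ne0\text{ for }\ell\notin a\}$, $a\ne a_{\max}$. By \eqref{Omz}, each of these is a countable union of compact sets $\Gamma$, each contained in some $a$-cone $\Omega$. By \eqref{P0}, it is enough to prove that every $\psi=\one_\Gamma(P)\psi$ lies in the sum of the ranges.

We choose $m$ and $\chi$ as in \eqref{choice}. By \eqref{P}, $e^{-itH}\psi\sim m(x/t)e^{-itH}\psi$. By Lemma \ref{DS}, there is a $\phi_2$ with
$$
J_\Omega^*m(x/t)e^{-itH}\psi\sim U_2(t)\phi_2 .
$$
Since $\Gamma\subset X_a$, the vector $\phi_2$ is slow. By Proposition \ref{der}, $U_2(t)\phi_2\sim U_3(t)\phi_3$, with $\phi_3$ slow. We expand $\phi_3$ in an orthonormal basis of $L^2(X_a)$. As $U_3$ is a tensor product, every coefficient is slow for $H^\Omega$. Proposition \ref{slow} then gives $\phi_3\in\cH_{\rm pp}(H^\Omega)\otimes L^2(X_a)$. By the Dollard comparison, and because $x/t$ concentrates on $\Gamma$,
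\begin{equation}\label{local}
e^{-itH}\psi\sim J_\Omega U_\Omega(t)\phi\qquad\text{for some }\phi\in\cH_{\rm pp}(H^\Omega)\otimes\Ran\one_\Gamma(2p_a).
\end{equation}

It remains to change the gauge. We have $\phi=\sum_\kappa\phi_\kappa$, where $\phi_\kappa=\one_{O_\kappa}(p_a)\phi$ and $\kappa$ runs over the orderings of $a$. If $\phi_\kappa\ne0$, then $\Omega\cap\Omega_\kappa$ is an $a$-cone, and $U_\Omega(t)\phi_\kappa$ concentrates in it. Lemma \ref{cone} gives a flat unitary isomorphism $\mathcal U:E^\Omega\to E^\kappa$ with $J_\Omega=J_\kappa(\mathcal U\otimes1)$ on this cone. Being flat, $\mathcal U$ intertwines $H^\Omega$ with $H^\kappa$. Hence \eqref{local} says that
$$
\psi=\sum_\kappa W_\kappa^+(\mathcal U\otimes1)\phi_\kappa ,
$$
where $\mathcal U$ depends on $\kappa$. This proves \eqref{AC}. The last assertions follow, since $H^\kappa+p_a^2$ is absolutely continuous on $\cH_\kappa^\pm$. \bull

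\noindent{\bf\large Proof of Corollary \ref{ident}}

\medskip\noindent The construction in Lemma \ref{cone} involves no choices. A permutation $\pi$ therefore maps $\Omega_\kappa$, $E^\kappa$, $H^\kappa$ and $J_\kappa$ to the corresponding objects for $\pi\kappa$. So the unitary map $W^\pm$ onto $\cH_{\rm pp}(H)^\perp$ commutes with the permutations, and it matches the invariant subspaces.

The orbits of the $\kappa$ are labeled by $(n_1,\dots,n_k)$, and the stabilizer of $\kappa$ consists of the permutations inside its clusters. The quotient of $\Omega_\kappa\cap X_\circ$ by this stabilizer has fundamental group $B_{n_1}\times\dots\times B_{n_k}$, which is mapped to $B_N$ by placing the braids side by side. \bull

\section{High-Velocity Limit and Unique Reconstruction}\label{inv}

In this section all $V_\ell^{\rm lr}=0$, $V=\sum_\ell V_\ell\circ L_\ell$, and $H_0=-\Delta$ on $X$.

\medskip\noindent{\bf\large Proof of Theorem \ref{hv}}

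\medskip\noindent Write $x=x_0+\tau\omega+y$ with $y\perp\omega$. For small $\epsilon$, we have $|L_\ell x|\ge c\jb\tau$ for all $\ell$ on the contractible set
$$
\Sigma=\{|y|<3\epsilon\jb\tau\},
$$
and the two far ends of $\Sigma$ lie in $\Omega_\pm$. We trivialize $E$ over $\Sigma$ by its space $F$ of parallel sections. In this gauge there is no vector potential in $\Sigma$; it is the analogue of the cone potential of \cite{BW}. Continuation from the two ends gives unitary maps $h_\pm:F\to F_\pm$, with $h_+h_-^{-1}={\rm Hol}_\omega(x_0)$.

Let $\mathcal N$ be the ball of radius $\epsilon$ around $x_0$. Let $\chi$ be a smooth function of $|y|/\jb\tau$, supported in $\Sigma$ and equal to $1$ for $|y|\le2\epsilon\jb\tau$. Take $f\in C_0^\infty(X)$ with $f=1$ near $0$. For $\phi\in C_0^\infty(\mathcal N,F)$ put
$$
\phi_v=e^{iv\omega\cdot x}f(p/\sqrt v)\phi .
$$
It differs from $e^{iv\omega\cdot x}\phi$ by $O(v^{-n})$ in norm, for all $n$. For large $v$, its Fourier transform is supported in $\Omega_+=-\Omega_-$.

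By scaling and non-stationary phase, the kernel of $e^{-itH_0}f(p/\sqrt v)$ and its gradient are bounded by $C_n(\sqrt v\,|x-x'|)^{-n}$ when $|x-x'|\ge c\jb{vt}$, for any fixed $c>0$ and large $v$. Thus, at distance at least $c\jb{vt}$ from $\mathcal N+2vt\omega$, the function $e^{-itH_0}\phi_v$ and its gradient have $L^2$ norm $O(v^{-n}\jb{vt}^{-n})$. The support of $1-\chi$ lies at such a distance, and $|V\chi|\le C\jb\tau^{-1-\mu}$. Therefore $u_\phi(t)=\chi e^{-itH_0}\phi_v$ satisfies
$$
\|(H-i\partial_t)u_\phi-Vu_\phi\|\le C_nv^{-n}\jb{vt}^{-n},\qquad\|Vu_\phi\|\le C\jb{vt}^{-1-\mu}.
$$

Put $\Phi^\pm=W^\pm_{\kappa_\pm}h_\pm\phi_v=\lim_{t\to\pm\infty}e^{itH}u_\phi(t)$. Duhamel's formula gives
$$
\sup_t\|e^{-itH}\Phi^\pm-u_\phi(t)\|\le C/v,\qquad\Phi^+-\Phi^-=i\int_\R e^{itH}(H-i\partial_t)u_\phi\,dt .
$$
Define $\Psi^\pm$ in the same way from $\psi\in C_0^\infty(\mathcal N,F)$. Then
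$$
(S_0h_-\phi_v,h_+\psi_v)=(\Phi^+,\Psi^+)-(\Phi^+-\Phi^-,\Psi^+)=(\phi,\psi)-i\int_\R(Vu_\phi,u_\psi)\,dt+O(v^{-2}).
$$
We substitute $\tau=2vt$. The integrand is bounded by $C\jb\tau^{-1-\mu}$, and for fixed $\tau$ it tends to $(V(\cdot+\tau\omega)\phi,\psi)$. Dominated convergence completes the proof. \bull

\noindent{\bf\large Proof of Theorem \ref{uniq}}

\medskip\noindent{\bf The statistics.} By Theorem \ref{hv} we know ${\rm Hol}_\omega(x)$ for all $x\in X(\omega)$. Fix $\omega$. The complex linear forms $L_\ell/L_\ell\omega$ are distinct, so we can choose $x_0$ such that the numbers $\zeta_\ell=-L_\ell x_0/L_\ell\omega$ have distinct imaginary parts. The complex line $Y=\{x_0+\zeta\omega:\zeta\in\C\}$ meets $X_\ell$ exactly at $\zeta=\zeta_\ell$.

Zariski's theorem \cite[Chapter 4, \S3]{Di} states the following: if a projective line meets a projective hypersurface transversally and only at smooth points, then the fundamental group of the punctured line maps onto that of the complement of the hypersurface. We apply it to the union of the $X_\ell$ and the hyperplane at infinity. It follows that $\pi_1(Y\cap X_\circ)\to P_N$ is onto.

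The group $\pi_1(Y\cap X_\circ)$ is generated by loops that go out along a horizontal line in the $\zeta$-plane and return along another one, with one $\zeta_\ell$ between the two. We close these loops far to the left and far to the right, inside the convex sets $\Omega_-$ and $\Omega_+$. Their holonomies are the known matrices ${\rm Hol}_\omega(x')^{-1}{\rm Hol}_\omega(x)$ on $F_-$. This determines $\rho$.

\medskip\noindent{\bf The potentials.} The second term in Theorem \ref{hv} now gives $\sum_\ell\int V_\ell(L_\ell x+\tau L_\ell\omega)\,d\tau$ for almost every $x$. Fix $\ell$, and take $z\in X_\ell$ with $\operatorname{Im}(L_{\ell'}z/L_{\ell'}\omega)\ne0$ for all $\ell'\ne\ell$. We replace $x$ by $x+nz$ and let $n\to\infty$. The term with $\ell$ does not change, and the others are $O(n^{-\mu})$.

As $\omega$ runs over $\Omega_+$, the direction of $L_\ell\omega$ runs over an open half circle. So we know the integrals of $V_\ell$ over almost all lines. We then know all line integrals of the convolution of $V_\ell$ with any test function. Such a convolution is smooth and $O(|y|^{-1-\mu})$, and the X-ray transform is injective on functions with this decay \cite[Chapter I]{He}. This determines $V_\ell$. \bull

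\section{Physical Considerations}

Theorem \ref{main} says that a collision of anyons has the same kinds of outcomes as a collision of ordinary particles, and that their probabilities add up to one. Although the statistical vector potential decays at the Coulomb rate, it contributes nothing to the Dollard phase $S_a$. Its effect at infinity is contained in the identifications $J_\kappa$.

The ordering of the clusters along the real axis is a choice of gauge. By Lemma \ref{cone}, another axis changes the wave operators by unitary maps of the internal states that are piecewise constant in the asymptotic momenta. This is the $N$-body counterpart of the change of gauge formula in \cite{BW}. For abelian anyons these maps are phases. For non-abelian anyons they can mix degenerate internal states, so a label for such a state has a meaning only together with the ordering.

Theorem \ref{uniq} shows that the pure braiding can be read from fast collisions in which the particles never come close to each other, whatever the short-range forces are. For \eqref{abelian} it gives $e^{2\pi i\alpha}$, that is, the flux modulo $2\pi$.

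\end{document}
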